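\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title[The blow-up set for supercritical NLS]
{Partial regularity at the blow-up time for the $L^2$ supercritical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a partial regularity theorem for the focusing NLS equation $i\partial_tu+\Delta u+|u|^\alpha u=0$ on $\R^d$, $d\geq1$. Let $s_c=\frac d2-\frac2\alpha$. If $0<s_c<1-\frac1{\sqrt2}$, then every $H^1$ solution that blows up in finite time does so on a nonempty compact set of Minkowski dimension at most $2s_c/(1-2s_c)$. Off this set it converges, at the blow-up time, in local Sobolev norms above the critical one. Nothing is assumed about symmetry, size, decay or blow-up rate. For solutions that blow up no faster than the log-log rate, the range extends to $s_c<\frac12$ and the bound improves to $2s_c$. We also obtain a time-averaged upper bound on the blow-up rate of nonradial solutions for $0<s_c<\frac12$, which is sharp when $d=2$. In the proof we cut the solution off along a sphere that recedes faster and faster. Low frequencies cannot catch up with the sphere, and high frequencies gain almost half a derivative on average when they cross it.
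\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

Let $d\geq 1$ and consider the focusing nonlinear Schr\"odinger equation
\begin{equation}
\label{E:NLS}
i\partial_tu+\Delta u+|u|^\alpha u=0,\qquad x\in\R^d .
\end{equation}
The scaling $u\mapsto r^{2/\alpha}u(r^2t,rx)$ preserves the $\dot H^{s_c}$ norm, where $s_c=\frac d2-\frac2\alpha$. We work in the $L^2$ supercritical, energy subcritical range $0<s_c<1$. Data in $H^1$ give rise to a unique maximal solution $u\in C([0,T);H^1)$, which conserves
$$
M=\|u\|_{L^2}^2,\qquad E=\frac12\|\nabla u\|_{L^2}^2-\frac1{\alpha+2}\|u\|_{L^{\alpha+2}}^{\alpha+2};
$$
see Cazenave \cite[Chap.~4]{Caz}. If $T<\infty$, then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\nearrow T$, and the scale invariant norm
$$
\|u\|_{Y}=\|u\|_{L^a_tL^p_x},\qquad p=\alpha+2,\quad a=\frac{p}{1-s_c},
$$
is infinite on $[0,T)\times\R^d$. We call $x_0$ a \emph{regular point} if this norm is finite on $[0,T)\times B(x_0,r)$ for some $r>0$. The remaining points form the \emph{blow-up set} $\Sigma$, which is closed. This paper concerns the problem of how large $\Sigma$ can be, and whether $u(t)$ has a limit away from it.

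In the $L^2$ critical case $s_c=0$, Merle \cite{M} constructed solutions that blow up at any given finite set. Merle--Rapha\"el \cite{MR1} conjectured that every blow-up solution converges in $L^2$ outside finitely many points, and a proof appears in the recent preprint \cite{MD}. For $s_c>0$ the geometry is richer. The self-similar solutions and the collapsing rings of Merle--Rapha\"el--Szeftel \cite{MRS1,MRS2} concentrate at a point. On the other hand, the quintic equation has solutions that blow up on a sphere, by Rapha\"el \cite{R}, Rapha\"el--Szeftel \cite{RS} and Holmer--Roudenko \cite{HR}, and the 3d cubic equation has solutions that blow up on a circle, by Holmer--Roudenko \cite{HRc} and Zwiers \cite{Z}. These spheres and circles have dimension exactly $2s_c$. Since a nonlinear concentration of width $r$ needs mass of order $r^{2s_c}$, it is natural to expect that $\dim\Sigma\leq 2s_c$ in general.

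Bounds of this kind are classical for parabolic problems; see Scheffer \cite{Sch} and Caffarelli--Kohn--Nirenberg \cite{CKN} for the Navier--Stokes equations and Vel\'azquez \cite{V} for the heat equation. For \eqref{E:NLS} with $s_c>0$, the general theory has been concerned with other questions. For radial solutions, it gives divergence of the critical norm \cite{MR2} and an upper bound on the blow-up rate \cite{MRS2}. Without symmetry, Yang \cite{Y} and Liu--Yang \cite{LY} have recently obtained criteria for finite time blow-up when $s_c\leq\frac12$. We know of no earlier result which gives even one regular point for a general blow-up solution with $s_c>0$. The obstacle is that the equation has no dissipation and no finite domain of dependence, so waves emitted by one singularity could refocus and create another one anywhere. Our main result resolves the question of partial regularity for an explicit range of powers in every dimension.

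\begin{theorem}
\label{T:main}
Let $d\geq1$ and $0<s_c<1-\frac1{\sqrt2}$, and put
$$
D=\frac{2s_c}{1-2s_c},\qquad s_*=\frac{1-2s_c}{2-2s_c}>s_c .
$$
Let $u$ be any $H^1$ solution of \eqref{E:NLS} that blows up at a time $T<\infty$.
\begin{enumerate}
\item The set $\Sigma$ is nonempty and compact, and its upper Minkowski dimension is at most $D$.
\item There is $u^*\in L^2(\R^d\setminus\Sigma)$ such that $\chi u(t)\to\chi u^*$ in $H^s$ as $t\nearrow T$, for all $s<s_*$ and all $\chi\in C_c^\infty(\R^d\setminus\Sigma)$.
\item If $\chi\in C_c^\infty(\R^d)$ equals $1$ near a point of $\Sigma$, then $\|\chi u(t)\|_{H^s}\to\infty$ as $t\nearrow T$, for all $s_c<s\leq1$.
\item We have $u(t)\to u^*$ in $L^2$ outside every neighborhood of $\Sigma$. Moreover, $|u(t)|^2dx\rightharpoonup|u^*|^2dx+\mathfrak m$, where $\mathfrak m$ is a nonnegative measure on $\Sigma$ of total mass $M-\|u^*\|_{L^2}^2$.
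\end{enumerate}
\end{theorem}

By (2) and (3), $\Sigma$ is also the set of points near which $u(t)$ is unbounded in $H^s$, for any one $s\in(s_c,s_*)$. Since $D<\sqrt2$, it is a null set whenever $d\geq2$. If $s_c<\frac14$, then $D<1$, so in every dimension $\Sigma$ is null and totally disconnected. For the 1d septic equation, for instance, $\dim\Sigma\leq\frac12$.

Theorem \ref{T:main} follows from two results which hold for all $0<s_c<\frac12$. The first bounds the blow-up set in terms of the blow-up rate.

\begin{theorem}
\label{T:cond}
Let $d\geq1$, $s_c>0$ and $\frac12\leq\beta<1-s_c$. Let $u$ be an $H^1$ solution of \eqref{E:NLS} that blows up at $T<\infty$ and satisfies
\begin{equation}
\label{E:beta}
\int_t^T(T-t')\|\nabla u(t')\|_{L^2}^2\,dt'\lesssim(T-t)^{2-2\beta}
\end{equation}
for $t$ near $T$. Then the conclusions of Theorem \ref{T:main} hold with
$$
D=\frac{2s_c\beta}{1-\beta},\qquad s_*=1-\beta .
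$$
\end{theorem}

A solution obeying the log-log bound $\|\nabla u(t)\|_{L^2}^2\lesssim\log|\log(T-t)|/(T-t)$ satisfies \eqref{E:beta} for every $\beta>\frac12$. For such solutions we obtain the expected bound $\dim\Sigma\leq2s_c$ for all $s_c<\frac12$. In particular they cannot blow up along a curve. The circles of \cite{R,HRc,Z} show that this last statement fails at $s_c=\frac12$.

The second result verifies \eqref{E:beta} for every solution.

\begin{theorem}
\label{T:rate}
Let $d\geq1$ and $0<s_c<\frac12$, and let $u$ be an $H^1$ solution of \eqref{E:NLS} on $[0,T)$, $T<\infty$. Then for $T/2\leq t<T$,
$$
\int_t^T(T-t')\|\nabla u(t')\|_{L^2}^2\,dt'\leq C\Big(E_+(T-t)^2+M^{\frac{2-s_c}{1-s_c}}(T-t)^{\frac{1-2s_c}{1-s_c}}\Big),
$$
where $E_+=\max(E,0)$ and $C$ depends only on $d$ and $\alpha$.
\end{theorem}

For $d=2$ this is the bound proved for radial solutions in \cite{MRS2}, in the same range $2<\alpha<4$. The collapsing rings constructed there show that the exponent of $T-t$ is optimal. Theorem \ref{T:rate} gives \eqref{E:beta} with $\beta=1/(2-2s_c)$, and then $\beta<1-s_c$ exactly when $s_c<1-\frac1{\sqrt2}$. Thus Theorems \ref{T:cond} and \ref{T:rate} imply Theorem \ref{T:main}.

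These results fall short of the expected picture in three respects. They do not reach $s_c\geq\frac12$, which includes the 3d cubic equation, and for $1-\frac1{\sqrt2}\leq s_c<\frac12$ the bound on $\Sigma$ needs a hypothesis on the rate. The unconditional bound $D$ agrees with $2s_c$ only to first order in $s_c$. Finally, we do not prove that $u(t)$ stays bounded in $H^1$ off $\Sigma$.

The starting point for Theorem \ref{T:cond} is an idea of Holmer--Roudenko \cite{HR}. A wave needs frequency about $(T-t)^{-1}$ to cover a unit distance in the time that remains, whereas a log-log solution of the $L^2$ critical equation concentrates at frequency about $(T-t)^{-1/2}$. They split the solution at a time-dependent frequency between the two. Above it they use dispersive estimates on the whole space, and below it finite speed of propagation. In this way they show that the solution keeps its regularity outside the blow-up core.

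We use the same splitting, at a frequency $V(t)\sim(T-t)^{-1+\kappa}$ with $\kappa>0$ small. The condition $\beta<1-s_c$ makes the frequencies above $V(t)$ small in $\dot H^{s_c}$, on average in time. In our setting, however, the position of the core is unknown, and a smooth cutoff $\chi$ is of no use: the nonlinearity $\chi|u|^\alpha u$ is not controlled by $\chi u$. We therefore use the \emph{sharp} cutoff $\phi$ to a ball whose boundary recedes at speed $V(t)$. Then $\phi u$ solves \eqref{E:NLS} itself, with a source on the moving sphere. Such sources are familiar from the work of Colliander--Kenig \cite{CoK} and Holmer \cite{H} on boundary value problems. The low frequencies that they generate are left behind by the sphere. For the high frequencies, a fixed sphere loses derivatives because of glancing waves. We avoid the loss by averaging over the center, the radius and the speed of the sphere; this takes the place of the bilinear estimates in \cite{HR}. The average over the center then counts the balls in which the small data theory can fail, and this gives the bound on the dimension.

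For Theorem \ref{T:rate} we use the mass-dependent virial multiplier invented by Yang \cite{Y} and developed by Liu--Yang \cite{LY}. What we add is to tie its density threshold to $T-t$, much as the localization radius is tied to $T-t$ in \cite{MRS2}.

Section \ref{S:standard} collects known estimates. High frequencies are treated in \S\ref{S:high} and low frequencies in \S\ref{S:low}, where the proof of Theorem \ref{T:cond} is completed. Theorem \ref{T:rate} is proved in \S\ref{S:rate}.

\section{Standard estimates}
\label{S:standard}

From now on $0<s_c<\frac12$. We write
$$
L=i\partial_t+\Delta,\qquad \D G(t)=\int_{-\infty}^te^{i(t-t')\Delta}G(t')\,dt',
$$
so that $f=-i\D Lf$ if $f$ vanishes for early times. For $N>0$, $P_{\leq N}$ is the spatial multiplier with symbol $m(\xi/N)$, where $m$ is smooth and radial, $0\leq m\leq1$, $m=1$ on $|\xi|\leq1$ and $m=0$ on $|\xi|\geq2$. Put $P_{>N}=1-P_{\leq N}$. The variable dual to $t$ is $\omega$, and $Y(I)=L^a_IL^p_x$.

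Define $q>2$ by $\frac2q=\frac{d\alpha}{2p}$. Then $(q,p)$ is Strichartz admissible, and
\begin{equation}
\label{E:exponents}
\frac2a+\frac dp=\frac d2-s_c,\qquad\frac\alpha a=1-\frac2q,\qquad a>p .
\end{equation}

\begin{lemma}[Strichartz estimates]
\label{L:Str}
For any interval $I$ with left endpoint $t_0$,
\begin{gather}
\label{E:Str1}
\|e^{it\Delta}f\|_{Y(\R)}\lesssim\|f\|_{\dot H^{s_c}},\\
\label{E:Str2}
\Big\|\int_{t_0}^te^{i(t-t')\Delta}|v|^\alpha v\,dt'\Big\|_{Y(I)}\lesssim\|v\|_{Y(I)}^{\alpha+1},\\
\label{E:Holder}
\||v|^\alpha g\|_{L^{q'}_IL^{p'}_x}\leq\|v\|_{Y(I)}^\alpha\|g\|_{L^q_IL^p_x}.
\end{gather}
\end{lemma}

\begin{proof}
See Cazenave--Weissler \cite{CW}. The first bound is the Strichartz estimate with time exponent $a$, followed by Sobolev embedding. The second follows from $\|e^{it\Delta}\|_{L^{p'}\to L^p}\lesssim|t|^{-2/q}$, the Hardy--Littlewood--Sobolev inequality and \eqref{E:exponents}. The third is H\"older's inequality.
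\end{proof}

Taking $g=\nabla u$ in \eqref{E:Holder} and using the Strichartz estimates, one sees that a solution in $Y([0,T))$ stays bounded in $H^1$. This is the blow-up criterion quoted in \S\ref{S:intro}.

\begin{lemma}[rough sources]
\label{L:sources}
Let $I$ be an interval with left endpoint $t_0$ and $|I|\leq1$.
\begin{enumerate}
\item Let $0<\epsilon<1$. If $H$ is supported in $I\times\R^d$ and has spatial frequency $\lesssim N$, then
$$
\|\D H\|_{Y(I)}\lesssim_\epsilon N^{s_c}\big\|\la\omega+|\xi|^2\ra^{-(1-\epsilon)/2}\widehat H\big\|_{L^2_{\omega,\xi}} .
$$
\item If $\chi\in C_c^\infty(\R^d)$, then
$$
\Big\|\int_{t_0}^te^{i(t-t')\Delta}[\Delta,\chi]g\,dt'\Big\|_{L^\infty_IL^2_x\cap L^q_IL^p_x}\lesssim_\chi\|g\|_{L^2_IH^{1/2}_x}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $b=(1+\epsilon)/2$. The Duhamel operator maps the Bourgain space $X_{0,b-1}$ to $X_{0,b}(I)$, which embeds in every admissible Strichartz space; see \cite{GTV} or \cite[\S2.6]{Tao}. Now apply Bernstein's inequality. Part (2) combines the dual of the local smoothing estimate \cite{CS}, the Strichartz estimates and the Christ--Kiselev lemma \cite{CK}, which applies since $q>2$.
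\end{proof}

Let $B_R=B(0,R)$ and let $dS_R$ be surface measure on $\partial B_R$ (counting measure if $d=1$).

\begin{lemma}[sharp cutoffs]
\label{L:balls}
Let $1\leq R\leq R_*$ and $0\leq s<\frac12$. With constants depending on $R_*$ and $s$,
\begin{gather}
\label{E:decay}
\la\zeta\ra|\widehat{\one_{B_R}}(\zeta)|+|\widehat{dS_R}(\zeta)|\lesssim\la\zeta\ra^{-(d-1)/2},\\
\label{E:cut}
\int_{\R^d}\|\one_{B(y,R)}f\|_{H^s}^2\,dy\lesssim\|f\|_{H^s}^2 .
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{E:decay} see Stein \cite[Chap.~VIII]{St}. By Plancherel's theorem in $y$, the left side of \eqref{E:cut} is a constant times
$$
\iint\la\eta+\zeta\ra^{2s}|\widehat{\one_{B_R}}(\zeta)|^2|\hat f(\eta)|^2\,d\zeta\,d\eta ,
$$
and $\la\zeta\ra^{2s-d-1}$ is integrable.
\end{proof}

We measure one derivative in space and half a derivative in time by
$$
\|f\|_W^2=\|\nabla f\|_{L^2_{t,x}}^2+\sup_{h>0}h^{-1}\|f(\cdot+h,\cdot)-f\|_{L^2_{t,x}}^2 .
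$$
Fix $0\leq\varphi\in C_c^\infty(-1,1)$ with $\int\varphi=1$, and let $S_Nf$ be the convolution in $t$ of $P_{\leq N}f$ with $N^2\varphi(N^2t)$. Then $\|S_Nf\|_W\leq\|f\|_W$. Since $\int\varphi=1$ and $\int\varphi'=0$, we also have
\begin{equation}
\label{E:SN}
\begin{aligned}
N\|f-S_Nf\|_{L^2_{t,x}}+\|\nabla(f-S_Nf)\|_{L^2_{t,x}}&\lesssim\|f\|_W,\\
\|\partial_tS_Nf\|_{L^2_{t,x}}+\|\Delta S_Nf\|_{L^2_{t,x}}&\lesssim N\|f\|_W .
\end{aligned}
\end{equation}

\begin{lemma}[half a time derivative]
\label{L:half}
If $u$ is an $H^1$ solution of \eqref{E:NLS} on a compact interval $J$, then
$$
\|\one_Ju\|_W^2\lesssim M+\int_J\big(\|\nabla u\|_{L^2}^2+\|u\|_{L^p}^p\big)\,dt .
$$
\end{lemma}

\begin{proof}
Denote the integrand by $e(t)$. If $t,t+h\in J$, the equation and Young's inequality give
\begin{align*}
\|u(t+h)-u(t)\|_{L^2}^2&=\int_t^{t+h}\Re\la\partial_tu(t'),u(t+h)-u(t)\ra\,dt'\\
&\lesssim\int_t^{t+h}\big(e(t')+e(t)+e(t+h)\big)\,dt' .
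\end{align*}
The integral of this over such $t$ is $\lesssim h\int_Je$. The times $t$ for which exactly one of $t$, $t+h$ lies in $J$ contribute at most $2hM$.
\end{proof}

\section{High frequencies across a moving sphere}
\label{S:high}

This section introduces the receding spheres and estimates the high frequencies that enter through them. The outcome is Prop.~\ref{P:high}. The analysis is linear, and we work in a frame where the final time is $0$ and the spheres have radius of order one.

Fix $0<\kappa<\frac12$ and $0<\tau\leq2^{-20}$. For $j\geq-1$ let
$$
t_j=-2^{-j}\tau,\qquad J_j=[t_j,t_{j+1}),\qquad V_j=2^{(1-\kappa)j}\tau^{-1},
$$
and let $V(t)=V_j$ on $J_j$. For a parameter $z=(y,\mu,\lambda)\in\R^d\times[1,2]\times[1,2]$, put
$$
R(t)=\mu+\lambda\int_t^0V(t')\,dt',\qquad\Omega=\{(t,x):\ t_{-1}<t<0,\ |x-y|<R(t)\},
$$
and $\phi=\one_\Omega$. Since $V_j|J_j|=2^{-\kappa j-1}$, we have $1\leq R(t)\leq R_*$ with $R_*$ depending only on $\kappa$. We write $L^2_zY$ for the space of square integrable functions of $z$ with values in $Y((t_{-1},0))$. Implicit constants may depend on $d$, $\alpha$, $\kappa$ and $\epsilon$, but not on $\tau$ or $j$.

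Let $dS$ be the space-time measure that is surface measure on $|x-y|=R(t)$ at each time, and let $n$ be the outer normal of this sphere. For $t_{-1}<t<0$ we have $\nabla\phi=-n\,dS$ and $\partial_t\phi=-\lambda V(t)\,dS$. Hence, for smooth $g$,
\begin{equation}
\label{E:comm}
[L,\phi]g=-\big(i\lambda V(t)g+n\cdot\nabla g\big)dS-\nabla\cdot(g\,n\,dS).
\end{equation}
The influence of the exterior of $\Omega$ on a function $f$ is measured by
\begin{equation}
\label{E:Z}
Zf=\phi f+i\D(\phi Lf).
\end{equation}
If $f$ is smooth and vanishes for $t$ near and below $t_{-1}$, then $Zf=-i\D[L,\phi]f$.

Fix $j\geq0$. We call $f$ a \emph{test function} if it is independent of $z$, belongs to $H^\infty(\R^{1+d})$, has bounded spatial frequency, and vanishes when $\dist(t,J_j)\geq|t_j|/8$. Let $N_k=2^{k-7}V_j$ for $k\geq0$, and define
$$
\Pi_0=P_{\leq8N_0},\qquad\Pi_k=P_{\leq8N_k}-P_{\leq4N_k}\quad(k\geq1),
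$$
$$
h_k=S_{N_k}f,\qquad g_k=f-h_k,\qquad f_k=h_k-h_{k-1}\quad(k\geq1).
$$
Thus $\Pi_0$ selects the \emph{low} frequencies $|\xi|\leq V_j/8$, and for $k\geq1$ the symbol of $\Pi_k$ is supported in $4N_k\leq|\xi|\leq16N_k$. Since $V_j^2|t_j|\geq\tau^{-1}$, we have $N_0^{-2}\leq|t_j|/64$. So all these functions are supported in the interior of $J_j^*=J_{j-1}\cup J_j\cup J_{j+1}$, where $V(t)\sim V_j$.

\begin{lemma}[frequency splitting]
\label{L:split}
Let $f$ be a test function and put
$$
G_k=[L,\phi]g_k+(1-\phi)Lh_k .
$$
Then, as distributions in $\Omega$,
\begin{equation}
\label{E:split}
Zf=-i\D\Pi_0G_0-i\sum_{k\geq1}\D\Pi_kG_k+\sum_{k\geq1}P_{>4N_k}(\phi f_k).
\end{equation}
\end{lemma}

\begin{proof}
We have $Zg_k=-i\D[L,\phi]g_k$ and $Zh_k=\phi h_k-h_k-i\D((1-\phi)Lh_k)$. Therefore $Zf=-i\D G_k+\phi h_k-h_k$ for each $k$. Apply $\Pi_k$ and sum over $k\geq0$. Here $\Pi_0h_0=h_0$, and $\Pi_kh_k=0$ for $k\geq1$. Writing $h_k=h_0+\sum_{1\leq l\leq k}f_l$, with $\sum_l\|f_l\|_{L^2_{t,x}}<\infty$ by \eqref{E:SN}, we find
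$$
\sum_{k\geq0}\Pi_k(\phi h_k)=\phi h_0+\sum_{l\geq1}P_{>4N_l}(\phi f_l).
$$
Finally, $\phi h_0-h_0$ vanishes in $\Omega$.
\end{proof}

The next lemma contains the averaging argument.

\begin{lemma}[averaged smoothing]
\label{L:average}
Let $\Theta_R$, $1\leq R\leq R_*$, be a measurable family of finite measures on $\R^d$ with $|\widehat{\Theta_R}(\zeta)|\lesssim\la\zeta\ra^{-(d-1)/2}$. Let $g\in H^\infty(\R^{1+d})$ be independent of $z$, supported in $J_j^*\times\R^d$, and of bounded spatial frequency. Then for $k\geq1$ and $0<\epsilon<1$,
$$
\big\|\D\Pi_k\big(\Theta_{R(t)}(\cdot-y)\,g\big)\big\|_{L^2_zY}\lesssim N_k^{s_c-\frac12+2\epsilon}\|g\|_{L^2_{t,x}} .
$$
\end{lemma}

\begin{proof}
Write $N=N_k$. We may replace $g$ by $\one_{J_l}g$ with $|l-j|\leq1$. On $J_l$ we have $R(t)=\mu+\lambda c_l-\lambda V_lt$ for a constant $c_l$. Set $\Theta_R=0$ for $R\notin[1,R_*]$, so that $H=\Theta_{R(t)}(\cdot-y)g$ is defined for all $\mu\in\R$. Let
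$$
\Phi(\nu,\zeta)=\int e^{-i\nu R}\,\widehat{\Theta_R}(\zeta)\,dR .
$$
By Plancherel's theorem in $R$,
\begin{equation}
\label{E:Phi}
\int|\Phi(\nu,\zeta)|^2\,d\nu\lesssim\la\zeta\ra^{1-d}.
\end{equation}
The space-time Fourier transform of $H$ is
$$
\widehat H(\omega,\xi)=c\iint e^{i\nu(\mu+\lambda c_l)-iy\cdot\zeta}\,\Phi(\nu,\zeta)\,\hat g(\omega+\lambda V_l\nu,\xi-\zeta)\,d\nu\,d\zeta .
$$
By Plancherel's theorem in $(\mu,y)\in\R^{1+d}$,
$$
\iint|\widehat H(\omega,\xi)|^2\,d\mu\,dy=c'\iint|\Phi(\nu,\zeta)|^2\,|\hat g(\omega+\lambda V_l\nu,\xi-\zeta)|^2\,d\nu\,d\zeta .
$$
Use Lemma \ref{L:sources}(1) and substitute $\omega'=\omega+\lambda V_l\nu$, $\eta=\xi-\zeta$. The square of the norm to be estimated is then $\lesssim N^{2s_c}\|g\|_{L^2_{t,x}}^2\sup_{\omega',\eta}\mathcal I$, where
$$
\mathcal I=\int_{|\xi|\sim N}\int_\R|\Phi(\nu,\xi-\eta)|^2\int_1^2\la\omega'+|\xi|^2-\lambda V_l\nu\ra^{-1+\epsilon}\,d\lambda\,d\nu\,d\xi .
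$$
For all real $A$ and $B$,
$$
\int_1^2\la A-\lambda B\ra^{-1+\epsilon}\,d\lambda\lesssim\la A\ra^{-1+\epsilon}.
$$
Indeed, if $|A|\geq4|B|$ then $|A-\lambda B|\geq|A|/2$, and otherwise the integral is $\lesssim\la B\ra^{-1+\epsilon}\lesssim\la A\ra^{-1+\epsilon}$. Together with \eqref{E:Phi} this gives
$$
\mathcal I\lesssim\int_{|\xi|\sim N}\la\xi-\eta\ra^{1-d}\la\omega'+|\xi|^2\ra^{-1+\epsilon}\,d\xi .
$$
The integral of $\la\xi-\eta\ra^{1-d}$ over a sphere of radius $\varrho\sim N$ is $\lesssim\log N$, uniformly in $\eta$. Also $\int_{\varrho\sim N}\la\omega'+\varrho^2\ra^{-1+\epsilon}d\varrho\lesssim N^{-1+2\epsilon}$. Hence $\mathcal I\lesssim N^{-1+4\epsilon}$.
\end{proof}

The other terms in \eqref{E:split} live in a thin layer around the sphere. To describe them, let
$$
K_N(t,x)=\frac{N^{d+2}}{(1+N^2|t|+N|x|)^{d+2}},
$$
$$
\delta(t,x)=\big||x-y|-R(t)\big|,\qquad w_N=\la N\delta\ra^{-d}.
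$$

\begin{lemma}[boundary layer]
\label{L:layer}
Let $N\geq1$. Let $g\geq0$ be continuous, independent of $z$ and supported in $J_j^*\times\R^d$. Then, with convolution in space-time,
\begin{align*}
\|K_N*(w_Ng)\|_{L^2_zY}&\lesssim N^{s_c+\frac12}\|g\|_{L^2_{t,x}},\\
\|K_N*(g\,dS)\|_{L^2_zY}&\lesssim N^{s_c+\frac32}\|g\|_{L^2_{t,x}} .
\end{align*}
\end{lemma}

\begin{proof}
We have $\int K_N\lesssim1$. Also $K_N*dS\lesssim N$, because a ball of radius $\varrho$ contains area $\lesssim\varrho^{d-1}$ of any sphere. By Cauchy--Schwarz,
$$
(K_N*(w_Ng))^2\lesssim K_N*(w_N^2g^2),\qquad(K_N*(g\,dS))^2\lesssim N\,K_N*(g^2dS).
$$
By \eqref{E:exponents}, $\|K_N\|_{L^{a/2}_tL^{p/2}_x}\sim N^{2+2s_c}$. So the squares of the two $Y$ norms are bounded by
$$
N^{2+2s_c}\iint w_N^2g^2\,dx\,dt\qquad\text{and}\qquad N^{3+2s_c}\int g^2\,dS .
$$
Integrate in $y$, using $\int w_N^2\,dy\lesssim N^{-1}$ and $\iint g^2\,dS\,dy\lesssim\|g\|_{L^2_{t,x}}^2$.
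\end{proof}

\begin{proposition}[high-frequency control]
\label{P:high}
Let $0<\epsilon<\frac12-s_c$. For every test function $f$,
$$
\sum_{k\geq1}\Big(\|\D\Pi_kG_k\|_{L^2_zY}+\|P_{>4N_k}(\phi f_k)\|_{L^2_zY}\Big)\lesssim V_j^{s_c-\frac12+\epsilon}\|f\|_W .
$$
\end{proposition}

\begin{proof}
Fix $k\geq1$ and write $N=N_k$. It suffices to bound the $k$th term by $N^{s_c-\frac12+\epsilon}\|f\|_W$. We use Lemma \ref{L:average} with $\epsilon/2$ in place of $\epsilon$.

For $[L,\phi]g_k$, use \eqref{E:comm} and take $\Theta_R$ to be $dS_R$ or a component of $\nabla\one_{B_R}$, as \eqref{E:decay} allows. The coefficient $\lambda V(t)$ is constant on each $J_l$ and is $O(N)$ on $J_j^*$. The divergence contributes a factor $O(N)$ on the support of $\Pi_k$. This gives the bound
$$
N^{s_c-\frac12+\epsilon}\big(N\|g_k\|_{L^2_{t,x}}+\|\nabla g_k\|_{L^2_{t,x}}\big),
$$
which suffices by \eqref{E:SN}. Next, $Lh_k$ has spatial frequency at most $2N$, so
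$$
\Pi_k\big((1-\phi)Lh_k\big)=-\Pi_k\big((P_{>N}\phi)Lh_k\big).
$$
Here take $\Theta_R=NP_{>N}\one_{B_R}$ and $g=N^{-1}Lh_k$, and use \eqref{E:decay} and \eqref{E:SN} again.

It remains to treat $P_{>4N}(\phi f_k)$. Let $\Psi$ be the kernel of $P_{\leq4N}$, and let $\tilde f=f_k+N^{-2}\partial_tf_k$. By \eqref{E:SN}, $\|\tilde f\|_{L^2_{t,x}}\lesssim N^{-1}\|f\|_W$. Since $P_{\leq4N}f_k=f_k$,
\begin{multline*}
P_{>4N}(\phi f_k)(t,x)\\
=\int_{-\infty}^t\!\int N^2e^{-N^2(t-t')}\Psi(x-x')\big(\phi(t,x)-\phi(t,x')\big)\tilde f(t',x')\,dx'\,dt' .
\end{multline*}
The left side vanishes unless $t\in J_j^*$. For such $t$, wherever the integrand is nonzero we have $t'\in J_j^*$ and $\delta(t,x')\leq|x-x'|$, and hence $\delta(t',x')\lesssim|x-x'|+N|t-t'|$. The rapid decay of the kernels now gives $|P_{>4N}(\phi f_k)|\lesssim K_N*(w_N|\tilde f|)$. Lemma \ref{L:layer} bounds the norm of this by $N^{s_c-\frac12}\|f\|_W$.
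\end{proof}

\section{Finite speed of propagation}
\label{S:low}

Of the terms in \eqref{E:split}, only $\D\Pi_0G_0$ remains. It consists of waves which start on or outside the sphere and move more slowly than the sphere recedes. Once it is estimated, we obtain a regularity criterion (Prop.~\ref{P:criterion}), a covering of $\Sigma$ (Prop.~\ref{P:cover}), and Sobolev bounds off $\Sigma$ (Lemma \ref{L:recurrence}).

\begin{lemma}[low-frequency control]
\label{L:low}
For every test function $f$,
$$
\|\phi\,\D\Pi_0G_0\|_{L^2_zY}\lesssim V_j^{s_c-\frac12}\|f\|_W .
$$
\end{lemma}

\begin{proof}
Write $V=V_j$, and let $\mathcal K(t,x)$ be the kernel of $\Pi_0e^{it\Delta}$. Suppose that $|x|\geq V|t|/2$. On the support $|\xi|\leq V/8$ of the symbol, the gradient of the phase $x\cdot\xi-t|\xi|^2$ has length at least $|x|/2$. Integration by parts gives
\begin{equation}
\label{E:kernel}
|\mathcal K(t,x)|+V^{-1}|\nabla\mathcal K(t,x)|\lesssim V^d\la Vx\ra^{-2d-2}.
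\end{equation}
Let $(t,x)\in\Omega$, and let $(t',x')\in\supp G_0$ with $t'\leq t$. Then $t'\in J_j^*$ and $|x'-y|\geq R(t')$. After time $t'$ the sphere recedes at speed at least $V_{j-1}\geq V/2$. Therefore
$$
|x-x'|\geq\delta(t',x')+R(t')-R(t)\geq\delta(t',x')+\tfrac12V(t-t').
$$
So \eqref{E:kernel} applies at $(t-t',x-x')$, where its right side is
$$
\lesssim V^{-2}K_V(t-t',x-x')\,w_V(t',x').
$$
Insert \eqref{E:comm} and move the divergence onto the kernel. We get
$$
\phi\,|\D\Pi_0G_0|\lesssim V^{-2}K_V*\Big(\big(V|g_0|+|\nabla g_0|\big)dS+w_V|Lh_0|\Big).
$$
The claim follows from Lemma \ref{L:layer} and \eqref{E:SN}, since $N_0\sim V$.
\end{proof}

\begin{proposition}[regularity criterion]
\label{P:criterion}
There is $\eta=\eta(d,\alpha)>0$ with the following property. Let $U$ be an $H^1$ solution of \eqref{E:NLS} on $I=[t_0,0)$, and let $0<\epsilon<\frac12-s_c$. There is a measurable function $A_1(z)\in[0,\infty]$ with
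\begin{equation}
\label{E:A1}
\|A_1\|_{L^2_z}\lesssim\sum_{j\geq0}V_j^{s_c-\frac12+\epsilon}\|\one_{J_j}U\|_W
\end{equation}
such that, if we put
$$
A_0(z)=\big\|e^{i(t-t_0)\Delta}\big(\one_{B(y,R(t_0))}U(t_0)\big)\big\|_{Y(I)},\qquad A=A_0+A_1,
$$
then $A(z)\leq\eta$ implies $\|\one_{B(y,1)}U\|_{Y(I)}\leq2A(z)$.
\end{proposition}

\begin{proof}
Let $U_j=\one_{J_j}U$. Then
\begin{equation}
\label{E:LUj}
LU_j=-\one_{J_j}|U|^\alpha U+i\delta_{t=t_j}U(t_j)-i\delta_{t=t_{j+1}}U(t_{j+1})
\end{equation}
is a measure in time with values in $L^2+L^{p'}$, so \eqref{E:Z} defines $ZU_j$. For large $N$, $S_NU_j$ is a test function. Lemma \ref{L:split}, Prop.~\ref{P:high} and Lemma \ref{L:low} give
\begin{equation}
\label{E:ZUj}
\|\phi\,ZS_NU_j\|_{L^2_zY}\lesssim V_j^{s_c-\frac12+\epsilon}\|U_j\|_W .
\end{equation}
For each $z$, $ZS_NU_j\to ZU_j$ in distributions as $N\to\infty$. Indeed, for $\psi\in C_c^\infty((t_{-1},0)\times\R^d)$ we have
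$$
\la\D(\phi LS_NU_j),\psi\ra=\la S_NLU_j,\phi\,\D^*\psi\ra,
$$
and $\phi\,\D^*\psi$ is continuous on $(t_{-1},0)$ with values in $L^2\cap L^p$. By lower semicontinuity of the norm and Fatou's lemma, \eqref{E:ZUj} holds for $\phi ZU_j$. Hence $A_1=\sum_{j\geq0}\|\phi ZU_j\|_{Y(I)}$ satisfies \eqref{E:A1}.

Let $v=\phi U$. Since $\phi$ takes only the values $0$ and $1$, we have $\phi|U|^\alpha U=|v|^\alpha v$. Sum \eqref{E:Z} over $j$, using \eqref{E:LUj}; at any time $t<0$ only finitely many terms are nonzero. For a.e.\ $t\in I$ we obtain
$$
v(t)=e^{i(t-t_0)\Delta}v(t_0)+\sum_{j\geq0}ZU_j(t)+i\int_{t_0}^te^{i(t-t')\Delta}|v|^\alpha v\,dt' .
$$
Multiply by $\phi$ and apply \eqref{E:Str2}. This gives
$$
\|v\|_{Y([t_0,t])}\leq A(z)+C\|v\|_{Y([t_0,t])}^{\alpha+1},\qquad t_0\leq t<0 .
$$
The left side is finite and continuous in $t$, and vanishes at $t_0$, because $U\in C(I;L^p)$. If $\eta$ is small and $A(z)\leq\eta$, a continuity argument gives $\|v\|_{Y(I)}\leq2A(z)$. Finally, $v=U$ on $B(y,1)$.
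\end{proof}

For the rest of this section $u$ is as in Theorem \ref{T:cond}, and constants may depend on $u$. We may assume $\beta>\frac12$: the hypothesis for $\beta=\frac12$ implies it for larger $\beta$, and the conclusions pass to the limit $\beta\searrow\frac12$. By \eqref{E:beta}, conservation of energy and dyadic summation, for small $\theta>0$,
\begin{equation}
\label{E:sums}
\int_0^{T-\theta}\big(\|u\|_{H^1}^2+\|u\|_{L^p}^p\big)\,dt\lesssim\theta^{1-2\beta},\qquad\int_{T-\theta}^T\|u\|_{H^1}\,dt\lesssim\theta^{1-\beta}.
\end{equation}
Since $s_c+\beta<1$, we can fix $\kappa$ so that for all sufficiently small $\epsilon>0$,
\begin{equation}
\label{E:kappa}
(1-\kappa)\big(\tfrac12-s_c-\epsilon\big)>\beta-\tfrac12 .
\end{equation}
We apply Prop.~\ref{P:criterion} to
$$
U(t,x)=r^{2/\alpha}u(T+r^2t,rx),
$$
with $r^2\tau$ small. Under this scaling, the mass and the space-time integrals of $|\nabla u|^2$ and $|u|^p$ are all multiplied by $r^{-2s_c}$. So Lemma \ref{L:half} and \eqref{E:sums} give
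$$
\|\one_{J_j}U\|_W\lesssim r^{-s_c}(2^{-j}r^2\tau)^{\frac12-\beta}.
$$
By \eqref{E:kappa} the series in \eqref{E:A1} converges geometrically, and
\begin{equation}
\label{E:A1bound}
\|A_1\|_{L^2_z}\lesssim r^{1-s_c-2\beta}\,\tau^{1-s_c-\beta-\epsilon}.
\end{equation}

\begin{proposition}[covering]
\label{P:cover}
Conclusions \textup{(1)} and \textup{(3)} hold with $D=2s_c\beta/(1-\beta)$.
\end{proposition}

\begin{proof}
Let $r$ be small and $\theta=r^{1/(1-\beta)}$. By \eqref{E:sums} we can choose $\tau$ with $\theta\leq r^2\tau\leq2\theta$ and $\|\nabla u(T-r^2\tau)\|_{L^2}\lesssim\theta^{-\beta}$. Then $\tau\sim r^{(2\beta-1)/(1-\beta)}$, which is less than $2^{-20}$ for small $r$. By \eqref{E:Str1}, \eqref{E:cut} and interpolation,
$$
\|A_0\|_{L^2_z}\lesssim\|U(t_0)\|_{H^{s_c}}\lesssim r^{-s_c}+\theta^{-\beta s_c}\lesssim r^{-D/2}.
$$
With this $\tau$, \eqref{E:A1bound} reads $\|A_1\|_{L^2_z}\lesssim r^{-D/2}\tau^{-\epsilon}$. Since $\epsilon$ is arbitrarily small,
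\begin{equation}
\label{E:count}
\|A\|_{L^2_z}^2\lesssim_{D'}r^{-D'}\qquad\text{for every }D'>D .
\end{equation}

Tile $\R^d$ by closed cubes $Q$ of diameter $\frac12$, and let $e(Q)$ be the mean of $A^2$ over $Q\times[1,2]^2$. Call $Q$ \emph{good} if $e(Q)\leq\eta^2$. By \eqref{E:count}, all but $O(r^{-D'})$ cubes are good. If $Q$ is good, there is $z$ with $y\in Q$ and $A(z)^2\leq e(Q)$. The ball $B(y,1)$ is a neighborhood of $Q$, and
\begin{equation}
\label{E:good}
\|\one_{B(y,1)}U\|_{Y(I)}\leq2e(Q)^{1/2}.
\end{equation}
So every point of $rQ$ is regular for $u$. Thus $\Sigma$ is covered by $O(r^{-D'})$ cubes of diameter $r/2$. This proves that it is compact and has upper Minkowski dimension at most $D$.

Fix one such $r$, and let $\mathcal G$ be the union of the good cubes. Since $a\geq p\geq2$, Minkowski's inequality and \eqref{E:good} give
$$
\|\one_{\mathcal G}U\|_{Y(I)}\leq\Big(\sum_{Q\text{ good}}\|\one_QU\|_{Y(I)}^p\Big)^{1/p}\lesssim\Big(\sum_Qe(Q)\Big)^{1/2}<\infty .
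$$
The complement of $\mathcal G$ is bounded. If $\Sigma$ were empty, a finite covering would therefore give $u\in Y([0,T))$, contrary to blow-up. This proves (1).

For (3), let $\chi=1$ near a point, which we take to be the origin. Suppose that $\|\chi u(T_n)\|_{H^s}$ is bounded for some $s>s_c$ and some $T_n\nearrow T$. We must show that the origin is regular, and we may assume $s<\frac12$. Fix $r$ so that $\chi(rx)=1$ for $|x|\leq R_*+1$, and take $\tau=(T-T_n)/r^2\to0$. By \eqref{E:A1bound}, $\|A_1\|_{L^2_z}\to0$. By Bernstein's inequality and \eqref{E:Str1},
$$
\|e^{it\Delta}f\|_{Y([0,\tau])}\lesssim\inf_{N\geq1}\big(\tau^{1/a}N^{d/2}+N^{s_c-s}\big)\|f\|_{H^s}=o(1)\|f\|_{H^s}.
$$
For $|y|\leq\frac12$ we may replace $U(t_0)$ by $\chi(r\,\cdot)U(t_0)$ in the definition of $A_0$. So \eqref{E:cut} shows that $A_0\to0$ in $L^2_z(\{|y|\leq\frac12\})$. For large $n$ there is thus a parameter $z$ with $|y|\leq\frac12$ and $A(z)\leq\eta$, and the origin is regular.
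\end{proof}

Off $\Sigma$ the nonlinearity is now under control, so smooth cutoffs can be used. The following recurrence on nested regions is modeled on \cite[\S4]{HR}. We use differences in place of derivatives because the nonlinearity need not be smooth. For $h\in\R^d$, let
$$
u_h(t,x)=u(t,x+h)-u(t,x),\qquad b_h(\chi)=\|\chi u_h\|_{L^\infty_{[0,T)}L^2_x}.
$$

\begin{lemma}[recurrence off the blow-up set]
\label{L:recurrence}
Let $\chi,\tilde\chi\in C_c^\infty(\R^d\setminus\Sigma)$, with $\tilde\chi=1$ near $\supp\chi$. Then for small $|h|$,
$$
b_h(\chi)^2\lesssim|h|^{2-2\beta}+|h|^{1-\beta}\,b_h(\tilde\chi).
$$
\end{lemma}

\begin{proof}
We have $L(\chi u_h)=\chi Lu_h+[\Delta,\chi](\tilde\chi u_h)$ and
$$
|\chi Lu_h|\lesssim\big(|u|^\alpha+|u(\cdot+h)|^\alpha\big)|\chi u_h| .
$$
Let $K\subset\R^d\setminus\Sigma$ be a compact neighborhood of $\supp\chi$. Choose $T_1$ so close to $T$ that $\|\one_Ku\|_{Y([T_1,T))}$ is small. Apply the Strichartz estimates and Lemma \ref{L:sources}(2) on $[T_1,T_2]$, absorb the nonlinear term by \eqref{E:Holder}, and let $T_2\nearrow T$. Since $\|u_h(t)\|_{L^2}\leq|h|\|\nabla u(t)\|_{L^2}\lesssim|h|$ for $t\leq T_1$, we obtain
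$$
b_h(\chi)^2\lesssim|h|^2+\int_{T_1}^T\|\tilde\chi u_h\|_{H^{1/2}}^2\,dt\lesssim|h|^2+\int_{T_1}^T\|\tilde\chi u_h\|_{L^2}\|u\|_{H^1}\,dt .
$$
Split the last integral at $T-|h|$, the time after which the frequency $|h|^{-1}$ can no longer travel a unit distance. Before that time use $\|u_h\|_{L^2}\leq|h|\|u\|_{H^1}$, and after it use $\|\tilde\chi u_h\|_{L^2}\leq b_h(\tilde\chi)$. The two bounds in \eqref{E:sums} give the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cond}]
By Prop.~\ref{P:cover}, only (2) and (4) remain. Start from $b_h\lesssim1$ and apply Lemma \ref{L:recurrence} $l$ times with nested cutoffs. This gives $b_h(\chi)\lesssim|h|^{(1-\beta)(1-2^{-l})}$. Hence $\chi u(t)$ is bounded in $H^s$ for every $s<1-\beta$. Moreover, $\chi|u|^\alpha u\in L^{a/(\alpha+1)}_{[0,T)}L^{p'}_x$, so the equation gives $\partial_t(\chi u)\in L^1_{[0,T)}H^{-2}_x$. Thus $\chi u(t)$ converges in $H^{-2}$, and by interpolation in $H^s$ for all $s<1-\beta$. The limits define $u^*$, and $\|u^*\|_{L^2}^2\leq M$. This proves (2).

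For a bounded Lipschitz function $\psi$,
$$
\Big|\frac d{dt}\int\psi|u|^2\,dx\Big|\leq2\|\nabla\psi\|_{L^\infty}M^{1/2}\|\nabla u\|_{L^2},
$$
and the right side is integrable on $[0,T)$ by \eqref{E:sums}. Taking cutoffs to the exterior of large balls, we see that the measures $|u(t)|^2dx$ are tight. Taking general $\psi$, we see that they converge weakly to a measure of mass $M$. By (2), this measure equals $|u^*|^2dx$ off $\Sigma$. Tightness and (2) also give convergence in $L^2$ outside each neighborhood of $\Sigma$. This proves (4).
\end{proof}

\section{Application to general blow-up solutions}
\label{S:rate}

In order to apply Theorem \ref{T:cond} to an arbitrary solution, we now prove Theorem \ref{T:rate}. The multiplier in the next lemma, its logarithmic average, and the use of the Gagliardo--Nirenberg inequality on hyperplanes are due to Yang \cite{Y} and Liu--Yang \cite[\S\S2--3]{LY}. We give full proofs in the form needed here. The notation of \S\S\ref{S:high}--\ref{S:low} is no longer in force.

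\begin{lemma}[one-dimensional multiplier]
\label{L:multiplier}
Let $\rho=f^2$ with $0\leq f\in H^1(\R)$ and $\int\rho=M>0$, and let $F(x)=\int_{-\infty}^x\rho$. For each $\theta>0$ there is a function $g_\theta$ with $0\leq g_\theta\leq M/\theta$ and $0\leq g_\theta'\leq1$, such that $g_\theta-F/\theta$ has compact support and
\begin{equation}
\label{E:projection}
\int(g_\theta-F/\theta)(g-g_\theta)\,dx\geq0\quad\text{for all Lipschitz $g$ with $g'\leq1$.}
\end{equation}
Further, let $\Lambda\geq1$ and $\theta_1>0$, and put
$$
\theta_0=e^{-\Lambda}\theta_1,\qquad G=\frac1\Lambda\int_{\theta_0}^{\theta_1}g_\theta\,\frac{d\theta}\theta .
$$
Then $G'=1$ on $\{\rho\geq\theta_1\}$, $G''\in L^2$, and
\begin{equation}
\label{E:Fisher}
\int|G''\rho'|\,dx\lesssim\Lambda^{-1}\|f'\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Define
$$
\rho_\ell(x)=2\int_0^1(1-s)\rho(x+s\ell)\,ds,\qquad\rho^*=\sup_{\ell\in\R}\rho_\ell .
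$$
Then $\rho\leq\rho^*\leq\|\rho\|_{L^\infty}$. Also $\rho^*\to0$ at infinity, since $\rho$ does and $\rho_\ell\leq2M/|\ell|$. For $\ell\neq0$, the mean of $\rho$ between $x$ and $x+\ell$ equals $f(x')^2$ for some intermediate point $x'$, and is at most $2\rho_{2\ell}(x)\leq2\rho^*(x)$. Integrating by parts,
$$
|\rho_\ell'(x)|=\frac2{|\ell|}\big|f(x')^2-f(x)^2\big|\lesssim\sqrt{\rho^*(x)}\;\mathcal Mf'(x),
$$
where $\mathcal M$ is the Hardy--Littlewood maximal operator. This bound is locally integrable and uniform in $\ell$. So $\rho^*$ is locally absolutely continuous, and
\begin{equation}
\label{E:maximal}
|\rho'|+|(\rho^*)'|\lesssim\sqrt{\rho^*}\;\mathcal Mf'\quad\text{a.e.}
\end{equation}

Let $\psi(x)=\theta^{-1}\int_0^xF-x^2/2$, and let $\bar\psi$ be its least concave majorant. By Taylor's formula,
$$
\psi(x+\ell)-\psi(x)-\ell\psi'(x)=\tfrac12\ell^2\big(\rho_\ell(x)/\theta-1\big).
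$$
Now $\bar\psi(x)=\psi(x)$ exactly when the tangent at $x$ lies above the graph of $\psi$, that is, when $\rho^*(x)\leq\theta$. At such points $\bar\psi'=\psi'$. On each component of the bounded open set $\{\rho^*>\theta\}$, the function $\bar\psi$ is affine. Thus $g_\theta=x+\bar\psi'$ is obtained from $F/\theta$ by linear interpolation, with slope $1$, across these components. In particular $0\leq g_\theta\leq M/\theta$, and almost everywhere
$$
g_\theta'=1\ \text{ on }\{\rho^*>\theta\},\qquad g_\theta'=\rho/\theta\leq1\ \text{ on }\{\rho^*\leq\theta\}.
$$
Since $g_\theta-F/\theta=(\bar\psi-\psi)'$, the integral in \eqref{E:projection} equals $\int(\bar\psi-\psi)(1-g')\geq0$.

Let $\vartheta=\min(\theta_1,\max(\rho^*,\theta_0))$. Integrating the formula for $g_\theta'$ gives
$$
\Lambda G'=\log(\vartheta/\theta_0)+\rho\,(\vartheta^{-1}-\theta_1^{-1}).
$$
So $G'=1$ on $\{\rho^*\geq\theta_1\}$, and $G''=0$ a.e.\ there. Elsewhere $\vartheta=\max(\rho^*,\theta_0)\geq\rho$, and by \eqref{E:maximal},
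$$
\Lambda|G''|\leq\frac{|\rho'|+|(\rho^*)'|}{\vartheta}\lesssim\frac{\mathcal Mf'}{\sqrt\vartheta}.
$$
Since $\vartheta\geq\theta_0$ and $|\rho'|\leq2\sqrt\vartheta\,|f'|$ on this set, the $L^2$ boundedness of $\mathcal M$ gives $G''\in L^2$ and \eqref{E:Fisher}.
\end{proof}

\begin{proposition}[virial inequality]
\label{P:virial}
Let $u\not\equiv0$ be an $H^1$ solution of \eqref{E:NLS} on $[0,T)$. For every $\theta_1>0$ there is a locally Lipschitz function $\mathcal V$ on $(0,T)$ such that, in distributions,
\begin{align}
\label{E:V1}
|\mathcal V'|&\leq CM^{3/2}\theta_1^{-1}\|\nabla u\|_{L^2},\\
\label{E:V2}
\mathcal V''&\leq-\alpha s_c\|\nabla u\|_{L^2}^2+C\big(E_++M\theta_1^{2/(1-2s_c)}\big).
\end{align}
The constant $C$ depends only on $d$ and $\alpha$.
\end{proposition}

\begin{proof}
Fix $1\leq k\leq d$, and let $x'$ denote the variables other than $x_k$. The marginal $\rho_k(t,x_k)=\int|u|^2dx'$ satisfies $\|(\sqrt{\rho_k})'\|_{L^2}\leq\|\partial_ku\|_{L^2}$. Apply Lemma \ref{L:multiplier} to it at each time, with $\Lambda$ to be chosen, to obtain $F^t$, $g_\theta^t$ and $G^t$. Local conservation of mass gives
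\begin{equation}
\label{E:continuity}
\partial_tF^t=-2\int\Im(\bar u\,\partial_ku)\,dx',\qquad\|\partial_tF^t\|_{L^1}\leq2M^{1/2}\|\nabla u\|_{L^2}.
\end{equation}
Hence $F^t-F^0\in L^1\cap L^\infty$, and we may define
$$
\mathcal E_\theta(t,s)=\frac\theta2\|g_\theta^s-F^0/\theta\|_{L^2}^2-\int g_\theta^s\,(F^t-F^0)\,dx_k .
$$
By \eqref{E:projection},
$$
\mathcal E_\theta(t,s)-\mathcal E_\theta(t,t)=\theta\int(g_\theta^t-F^t/\theta)(g_\theta^s-g_\theta^t)\,dx_k+\frac\theta2\|g_\theta^s-g_\theta^t\|_{L^2}^2\geq0 .
$$
Put
$$
\mathcal V_k(t)=\frac1\Lambda\int_{\theta_0}^{\theta_1}\big(\mathcal E_\theta(t,t)-\mathcal E_\theta(0,0)\big)\frac{d\theta}\theta,\qquad\mathcal V=\sum_{k=1}^d\mathcal V_k .
$$
From $\mathcal E_\theta(s,s)\leq\mathcal E_\theta(s,t)$ we get, for all $s$ and $t$,
\begin{equation}
\label{E:support}
\mathcal V_k(s)-\mathcal V_k(t)\leq I_{k,t}(s):=-\int G^t\,(F^s-F^t)\,dx_k .
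\end{equation}
Since $0\leq G^t\leq e^\Lambda M/\theta_1$, \eqref{E:continuity} and \eqref{E:support} give \eqref{E:V1}.

Now fix $t$ and write $G=G^t$. By \eqref{E:continuity}, $I_{k,t}'(s)=2\Im\int G(x_k)\,\bar u\,\partial_ku\,dx$. The localized virial identity (see \cite{OT} or \cite[\S6.5]{Caz}) gives
$$
I_{k,t}''(s)=4\int G'|\partial_ku|^2\,dx-\frac{2\alpha}p\int G'|u|^p\,dx+\int G''\rho_k'\,dx_k ,
$$
with $u$ evaluated at time $s$. For our $G$ this follows from the case of smooth weights by mollification, because $G$ and $G'$ are bounded and continuous, $G''\in L^2$, and $\rho_k'$ is continuous in time with values in $L^2$. In particular $I_{k,t}$ is $C^2$. Set $s=t$, sum over $k$, and use Lemma \ref{L:multiplier}:
$$
\sum_kI_{k,t}''(t)\leq\Big(4+\frac C\Lambda\Big)\|\nabla u\|_{L^2}^2-\frac{2d\alpha}p\|u\|_{L^p}^p+\frac{2\alpha}p\sum_k\int_{\{\rho_k<\theta_1\}}|u|^p\,dx .
$$
Since $d\alpha-4=2\alpha s_c$, conservation of energy gives
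$$
4\|\nabla u\|_{L^2}^2-\frac{2d\alpha}p\|u\|_{L^p}^p=2d\alpha E-2\alpha s_c\|\nabla u\|_{L^2}^2 .
$$
Fix $\Lambda$ so that $C/\Lambda\leq\alpha s_c/2$.

Let $\gamma=(d-1)\alpha/4$, so that $1-\gamma=\alpha(1-2s_c)/4>0$. The Gagliardo--Nirenberg inequality in $x'$ states that
$$
\int|u|^p\,dx'\lesssim\rho_k^{\,1+\frac\alpha2-\gamma}\Big(\int|\nabla u|^2\,dx'\Big)^\gamma ;
$$
for $d=1$ this is trivial. By the inequalities of H\"older and Young,
\begin{align*}
\frac{2\alpha}p\sum_k\int_{\{\rho_k<\theta_1\}}|u|^p\,dx&\leq C\theta_1^{\alpha/2}M^{1-\gamma}\|\nabla u\|_{L^2}^{2\gamma}\\
&\leq\frac{\alpha s_c}2\|\nabla u\|_{L^2}^2+CM\theta_1^{2/(1-2s_c)} .
\end{align*}
Thus $\sum_kI_{k,t}''(t)\leq B(t)$, where $B$ is the right side of \eqref{E:V2}, a continuous function. By \eqref{E:support}, at every $t\in(0,T)$,
$$
\limsup_{h\to0}\frac{\mathcal V(t+h)+\mathcal V(t-h)-2\mathcal V(t)}{h^2}\leq B(t).
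$$
A continuous function whose upper symmetric second derivative is everywhere nonpositive is concave. Applying this to $\mathcal V$ minus a second primitive of $B$ gives \eqref{E:V2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rate}]
We may assume $M>0$. Let $0<\tau\leq T/2$. Choose $\zeta\in C_c^\infty(T-2\tau,T)$ with $0\leq\zeta\leq1$, $\zeta=1$ on $[T-\tau,T-\tau/2]$ and $|\zeta'|\lesssim\tau^{-1}$. Test \eqref{E:V2} against $\zeta^2$, integrate by parts, and use \eqref{E:V1}:
$$
\int\zeta^2\|\nabla u\|_{L^2}^2\,dt\lesssim\frac{M^{3/2}}{\theta_1}\int\zeta|\zeta'|\,\|\nabla u\|_{L^2}\,dt+\tau\big(E_++M\theta_1^{2/(1-2s_c)}\big).
$$
By Young's inequality,
$$
\frac1\tau\int_{T-\tau}^{T-\tau/2}\|\nabla u\|_{L^2}^2\,dt\lesssim\frac{M^3}{\theta_1^2\tau^2}+E_++M\theta_1^{2/(1-2s_c)} .
$$
Take $\theta_1=(M/\tau)^{(1-2s_c)/(2-2s_c)}$. The right side becomes $E_++2M(M/\tau)^{1/(1-s_c)}$. Multiply by $\tau^2$ and sum over $\tau=2^{-j}(T-t)$, $j\geq0$. The series converges because $s_c<\frac12$, and its sum is the stated bound.
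\end{proof}

Theorem \ref{T:main} now follows from Theorem \ref{T:cond} with $\beta=1/(2-2s_c)$.

\end{document}
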